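# A pointwise local limit theorem with optimal exponent, and the equivalence of static and dynamic points of view, for ballistic random walks in i.i.d. environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random walk in a uniformly elliptic i.i.d. environment on $\mathbb Z^d$, $d\ge2$, under Sznitman's ballisticity condition. We prove that at every site the quenched transition probability equals the annealed one times a prefactor, up to an error $n^{-d/2-\gamma+o(1)}$. Here $\gamma=1/4$ for $d=2$ and $\gamma=1/2$ for $d\ge3$, and both values are optimal. We also prove that for $d\ge4$ the static and dynamic points of view are equivalent for every ballistic walk in an elliptic i.i.d. environment, without uniform ellipticity or any quantitative ballisticity condition. For $d=2,3$ we prove this under a moment condition.

## 1. Introduction

### 1.1. Background

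Throughout, $d\ge2$ and $\mathcal E_d=\{\pm e_1,\dots,\pm e_d\}$. An environment $\omega$ attaches to each $x\in\mathbb Z^d$ a probability vector $\omega(x,\cdot)$ on $\mathcal E_d$. These vectors are i.i.d. under a law $P$, with expectation $E$ and norms $\|\cdot\|_p$. The law is *elliptic* if $\min_e\omega(0,e)>0$ a.s., and *uniformly elliptic* if $\min_e\omega(0,e)\ge\eta$ a.s. for a constant $\eta>0$.

Under the quenched law $P^x_\omega$, the Markov chain $X$ starts at $x$ and steps from $y$ to $y+e$ with probability $\omega(y,e)$. The joint law of $(\omega,X)$ is $\mathbf P^x$, and its second marginal is the annealed law $\mathbb P^x$. We often omit the superscript $0$.

**Definition 1.1.** The walk is *directionally transient* if $\langle X_n,\ell\rangle\to\infty$ a.s. for some direction $\ell$. It is *ballistic* if $X_n/n\to v$ a.s. for a deterministic $v\ne0$.

### 1.2. Conditions for ballisticity

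Sznitman's condition $(T')$ asks that, for every $\theta<1$ and every $\ell$ in a nonempty open set of directions, $\langle X_n,\ell\rangle$ passes $-r$ before $r$ with annealed probability $O(e^{-r^\theta})$.

For uniformly elliptic laws, $(T')$ implies ballisticity [20]. It is equivalent to the exponential condition $(T)$ of [19], by [11], and to the polynomial condition of [3], which is recalled in Appendix A.2. As in [2], we write $(\mathscr P)$ for any of these.

### 1.3. The environment viewed from the particle

Let $\sigma_x\omega=\omega(x+\cdot,\cdot)$. The process $\sigma_{X_n}\omega$ is Markov, with kernel $\mathfrak R\varphi(\omega)=\sum_e\omega(0,e)\varphi(\sigma_e\omega)$. A probability measure $Q$ on environments is *invariant* if $Q\mathfrak R=Q$. The static and dynamic points of view are called equivalent when some invariant $Q$ is equivalent to $P$.

**Theorem 1.2** (Kozlov [13]). *Let $P$ be elliptic and i.i.d., and let $Q\ll P$ be invariant. Then $Q$ is equivalent to $P$, it is the only such measure, and the process $\sigma_{X_n}\omega$ started from $Q$ is ergodic.*

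### 1.4. Known results

Bolthausen and Sznitman [6] constructed $Q$ for certain non-nestling walks at low disorder in $d\ge4$. Rassoul-Agha [16] obtained equivalence on half-spaces under Kalikow's condition.

Berger, Cohen and Rosenthal [2] assumed $d\ge4$, uniform ellipticity and $(\mathscr P)$. They proved that $Q$ exists, that $f=dQ/dP$ has all moments, and that
$$\sum_x\big|P^0_\omega(X_n=x)-\mathbb P^0(X_n=x)f(\sigma_x\omega)\big|\to0\qquad P\text{-a.s.}\tag{1.1}$$
Peretz [15] extended the existence of $Q$ and (1.1) to $d=2,3$, and estimated the tail of $f$. These theorems give no rate in (1.1), and (1.1) does not determine the quenched probability of any given site. Pointwise theorems with a prefactor are known in other models, such as balanced environments [8] and stochastic flows [9].

Without uniform ellipticity, Sabot [18] determined when $Q$ exists for Dirichlet environments in $d\ge3$, using identities special to that law. Finally, a recent preprint of OpenAI [14] shows that under uniform ellipticity, directional transience implies ballisticity.

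### 1.5. Main results

Set
$$\gamma=\tfrac14\quad(d=2),\qquad\gamma=\tfrac12\quad(d\ge3).$$
We write $n^{-\xi(1)}$ for a quantity that decays faster than every power of $n$.

**Theorem 1.3.** *Let $d\ge2$, and let $P$ be uniformly elliptic, i.i.d. and satisfy $(\mathscr P)$. Put $f=dQ/dP$. For all $p<\infty$ and $\epsilon>0$ there is $C$ such that, for all $n\ge1$,*
$$\sup_x\big\|P^0_\omega(X_n=x)-\mathbb P^0(X_n=x)f(\sigma_x\omega)\big\|_p\le Cn^{-d/2-\gamma+\epsilon}.\tag{1.2}$$
*Moreover, with $P$-probability $1-n^{-\xi(1)}$, and hence a.s. for all large $n$,*
$$\sup_x\big|P^0_\omega(X_n=x)-\mathbb P^0(X_n=x)f(\sigma_x\omega)\big|\le n^{-d/2-\gamma+\epsilon},$$
*and the sum in (1.1) is at most $n^{-\gamma+\epsilon}$.*

The exponent cannot be increased in any dimension, even for $p=1$. Let $\varepsilon_n$ be the expectation of the sum in (1.1).

**Theorem 1.4.** *We have $\frac1N\sum_{N\le n<2N}\varepsilon_n=N^{-\gamma+o(1)}$ in each of the following cases.*

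1. *$d\ge3$, $P$ is as in Theorem 1.3, and the local drift $\sum_e\omega(0,e)e$ is not a.s. constant.*
2. *$d=2$, $\omega(z,\pm e_1)=a_\pm$ and $\omega(z,\pm e_2)=a_0\pm\lambda s_z$. Here $a_+>a_->0$, $a_0>\lambda>0$, and the $s_z$ are independent fair signs.*

The next result removes both uniform ellipticity and $(\mathscr P)$ from the existence theorem of [2]. Let $V$ be the number of distinct sites visited between two consecutive regeneration times (see Section 2.1).

**Theorem 1.5.** *Let $P$ be elliptic and i.i.d., and let the walk be ballistic. If $d=3$, assume that $V\log V$ is integrable. If $d=2$, assume that $V^2$ is integrable. Then there is a unique invariant probability measure equivalent to $P$.*

*For $d\ge4$, a directionally transient walk in an elliptic i.i.d. environment has such a measure if and only if it is ballistic.*

The last statement rests on the preprint [14]. Nothing else in this paper depends on it.

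**Corollary 1.6.** *Given the two estimates of [14] quoted in Appendix A.2, condition $(\mathscr P)$ in Theorem 1.3 can be replaced by directional transience.*

### 1.6. Remarks about lower dimensions

The exponent $1/4$ reflects the fact that two planar walks meet about $\sqrt n$ times. We do not identify the factor $n^{o(1)}$ in any dimension. For $d=2,3$ and laws that are merely elliptic, we do not know whether the moment condition of Theorem 1.5 is needed.

### 1.7. Structure of the paper and general remarks

Section 2 collects preliminaries. Sections 3–5 prove Theorem 1.3, Section 6 proves Theorem 1.4, and Sections 7–8 prove Theorem 1.5. No result of [2] or [15] is used.

Exposing the environment site by site is the method of [6, 1, 2, 15]. Those papers expose it in the direction of motion and then need intersection estimates. We expose it in the opposite direction. The flux arriving at a site is then essentially annealed, and the gradient that multiplies it is controlled by an energy estimate. The combination of resampling with energy estimates is in the spirit of Gloria and Otto [10]. Lemma 3.2 adapts the tube construction behind Sznitman's quenched exit estimates [19].

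Theorem 1.5 is proved by a second moment method, as in [6, 22]. It uses the common regeneration levels of [17]; see also [4].

Constants $c,C$ may change from line to line.

## 2. Notation and other preliminary results

The walk is ballistic, and after relabelling the axes $v_1>0$. We call $x_1$ the *level* of $x$. We write $|x|$ for the $\ell^1$ norm, and $x\leftrightarrow n$ when $|x|+n$ is even. Let $T_l$ be the hitting time of level $l$, and let $D$ be the first time the walk is below its starting level. Put
$$p_k(y,z)=P^y_\omega(X_k=z),\qquad\bar p_k(x)=Ep_k(0,x),\qquad f_k(z)=\sum_yp_k(y,z),$$
and $f_k=f_k(0)$. Then $Ef_k=1$, and $f_k$ depends only on the sites within distance $k$ of $0$.

### 2.1. Regeneration times

A level $l$ above the start of a path is a *cut* if the path reaches $l$ and never goes below $l$ afterwards. The regeneration times $\tau_1<\tau_2<\cdots$ are the hitting times of the cuts of $X$. The pieces of $X$ between them are called *slabs*.

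A *bridge* of height $l'-l>0$ is a finite path from level $l$ to level $l'$ whose sites, except the last, have levels in $[l,l')$. It is *irreducible* if it has no cut in $(l,l')$. The quenched weight of a finite path $\pi$ is denoted by $\omega(\pi)$.

**Theorem 2.1** ([21, 23]). *Let $P$ be elliptic and i.i.d., with $\langle X_n,e_1\rangle\to\infty$ a.s. Then $\kappa:=\mathbb P(D=\infty)>0$ and all $\tau_j$ are finite. The slabs, translated to start at $0$, are i.i.d. and independent of the path up to $\tau_1$. A slab equals a given irreducible bridge $\pi$ with probability $E\omega(\pi)$. Under $\hat{\mathbb P}=\mathbb P(\cdot\mid D=\infty)$, the piece before $\tau_1$ is one more such slab.*

With $r_0=1$, we have
$$r_l:=\hat{\mathbb P}(l\text{ is a cut})=\mathbb P(T_l<D)\downarrow\kappa.\tag{2.1}$$
So a slab has mean height $1/\kappa$. Ballisticity and the law of large numbers then give $\bar\tau:=\hat{\mathbb E}\tau_1<\infty$ and $\hat{\mathbb E}X_{\tau_1}=\bar\tau v$. The variable $V$ of Theorem 1.5 is $\#\{X_t:t<\tau_1\}$ under $\hat{\mathbb P}$. We call it the *size* of the slab.

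**Theorem 2.2** (Sznitman [20]). *Under uniform ellipticity and $(\mathscr P)$, there is $a>1$ with $\mathbb P(\tau_1>t)\le Ce^{-(\log t)^a}$. Also, for each $\theta<1$, $\mathbb P(\max_{t\le\tau_1}|X_t|>r)\le C_\theta e^{-r^\theta}$.*

### 2.2. Martingale inequalities

We use two inequalities from [7]. For a martingale with increments $\Delta_i$ and $p\ge2$,
$$c_p\Big\|\sum\Delta_i^2\Big\|_{p/2}\le\Big\|\sum\Delta_i\Big\|_p^2\le C_p\Big\|\sum\Delta_i^2\Big\|_{p/2}.\tag{2.2}$$
For any variables $A_i\ge0$, any filtration $(\mathcal F_i)$ and $q\ge1$,
$$\Big\|\sum E[A_i\mid\mathcal F_i]\Big\|_q\le C_q\Big\|\sum A_i\Big\|_q.\tag{2.3}$$

### 2.3. Negligible quantities

From here to the end of Section 6 we assume the hypotheses of Theorem 1.3. Let $N$ be large. All times and sites are $O(N)$, and all estimates are uniform over them. We write $n\asymp N$ if $n/N$ lies between two fixed positive constants.

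A variable bounded by a power of $N$ is *negligible* if its $L^1$ norm is $N^{-\xi(1)}$. The same then holds in every $L^p$. For $A,B\ge0$ bounded by a power of $N$, we write
$$A\lesssim B\quad\text{if}\quad A\le N^{o(1)}B+\text{negligible},$$
with a deterministic $o(1)$. This relation is preserved by products, fixed powers, sums of polynomially many terms and conditional expectations.

Fix $a'\in(1/a,1)$ and set
$$R=\lceil e^{(\log N)^{a'}}\rceil,\qquad b=\lceil(\log N)^{2/59}\rceil,\qquad L=b^{30}.$$
Then $L\ll R=N^{o(1)}$. By Theorem 2.2, both of the following have annealed probability $N^{-\xi(1)}$:

- one of the first $O(N)$ regeneration gaps, including $\tau_1$, exceeds $R$;
- the walk ever goes $L-1$ levels below its start.

Apply Hoeffding's inequality to the centred variables $X_{\tau_{j+1}}-X_{\tau_j}-v(\tau_{j+1}-\tau_j)$, truncated at gaps of length $R$. This gives
$$\mathbb P\big(|X_k-kv|>R^2\sqrt k\text{ for some }k\le CN\big)=N^{-\xi(1)}.\tag{2.4}$$
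In particular, $p_k(y,z)$ is negligible unless $|z-y-kv|\le R^2\sqrt k$.

### 2.4. An annealed estimate

Let $\Sigma$ be $\bar\tau^{-1}$ times the covariance of $X_{\tau_1}-v\tau_1$ under $\hat{\mathbb P}$. For $x\leftrightarrow k$, let $\mathfrak g_k(x)$ be twice the Gaussian density with mean $kv$ and covariance $k\Sigma$. Let it be $0$ for other $x$, and put $\mathfrak g_0=\mathbf 1_{\{0\}}$. If $k$ and $k'$ are comparable, $x\leftrightarrow k$ and $x'\leftrightarrow k'$, then
$$|\mathfrak g_k(x)-\mathfrak g_{k'}(x')|\le Ck^{-(d+1)/2}\big(1+|x-x'-(k-k')v|+|k-k'|^{1/2}\big).\tag{2.5}$$

**Lemma 2.3.** *For $t\ge1$ and all $w$,*
$$\Big|\sum_{j\ge1}\mathbb P(\tau_j=t,\ X_{\tau_j}=w)-\bar\tau^{-1}\mathfrak g_t(w)\Big|\lesssim t^{-(d+1)/2}.$$

The proof is standard and is given in Appendix A.1.

## 3. The flux into a site

Let $\mathcal G_z$ be generated by the environment at levels $\ge z_1-L$. This section shows that, given $\mathcal G_z$, the flux into $z$ is the annealed flux times a factor of order $N^{o(1)}$. The factor does not depend on where or when the walk started.

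**Lemma 3.1.** *There are $\mathcal G_z$-measurable variables $0\le\Phi(z)\le N^{o(1)}$ such that*
$$\big|E[p_k(y,z)\mid\mathcal G_z]-\Phi(z)\bar p_k(z-y)\big|\lesssim(1+k)^{-(d+1)/2},\tag{3.1}$$
$$\big|E[f_k(z)\mid\mathcal G_z]-\Phi(z)\big|\lesssim(1+k)^{-1/2}.\tag{3.2}$$
*Moreover,*
$$|\bar p_k(x)-\mathfrak g_k(x)|\lesssim(1+k)^{-(d+1)/2}.\tag{3.3}$$

*Proof.* The bounds are trivial for $k<2R^2$, so let $k\ge2R^2$. Split a $k$-step path from $y$ to $z$ at its first visit to its highest cut not exceeding $z_1-L$.

Suppose all regeneration gaps are at most $R$. Then $[k-R^2,k]$ contains more than $L$ regeneration times, and their levels are distinct and at most $z_1$. So the cut exists, and the second piece has at most $R^2$ steps. Hence, up to a negligible term,
$$p_k(y,z)=\sum_{s\le R^2}\ \sum_{w:\,w_1\le z_1-L}A_{k-s}(y,w)B_s(w,z).$$
Here $A_t(y,w)=P^y_\omega(T_{w_1}=t,X_t=w)\mathbf 1\{w_1>y_1\}$. The factor $B_s(w,z)$ is the weight of the $s$-step paths from $w$ to $z$ that stay at levels $\ge w_1$ and have no cut in $(w_1,z_1-L]$.

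The factor $A_t(y,w)$ depends only on levels below $w_1$, so it is independent of $\mathcal G_z$ and $B_s(w,z)$ jointly. Also
$$\kappa\,EA_t(y,w)=\sum_j\mathbb P(\tau_j=t,\ X_{\tau_j}=w-y).$$
Finally, $B_s(w,z)\le1$, and it vanishes unless $|z-w|\le s$ and $z-w\leftrightarrow s$. Lemma 2.3 and (2.5) therefore give (3.1), with $\mathfrak g_k$ in place of $\bar p_k$, for
$$\Phi(z)=(\kappa\bar\tau)^{-1}\sum_{s,w}E[B_s(w,z)\mid\mathcal G_z]\le CR^{2d+2}.$$

Summing over $y$ and using (2.4) gives (3.2). Taking expectations in (3.2) with $k=N$ gives $|E\Phi(z)-1|\lesssim N^{-1/2}$. Taking expectations in the version of (3.1) just proved now gives (3.3), and (3.1) follows. ∎

**Lemma 3.2.** *For $K\ge1$ we have $K\lesssim E[\sum_{k<K}f_k(z)\mid\mathcal G_z]$. In particular, $1\lesssim\Phi(z)$.*

*Proof.* Take $z=0$. For $0\le j\le b^{27}$, choose a site $w_j$ of level $-jb^3$ within distance $d$ of the line $\mathbb Rv$, with $w_0=0$. Let $e^{-\chi_j}$ be the total weight of the bridges from $w_j$ to $w_{j-1}$ with at most $C_1b^3$ steps, where $C_1$ is large. The $\chi_j$ are independent, and $0\le\chi_j\le Cb^3$ by uniform ellipticity.

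We claim that $E\chi_j\le Cb^2$. From $w_j$, take $b^2$ steps in direction $e_1$. Then run for $\lfloor(b^3-3b^2)/v_1\rfloor$ steps, staying within $b^2/2$ of the straight motion with velocity $v$. Finally reach $w_{j-1}$ in at most $Cb^2$ prescribed steps. By (2.4) at scale $b^3$, the middle part has quenched probability at least $1/2$ outside an event of probability $O(1/b)$. This proves the claim.

Hoeffding's inequality now gives $P(\sum_j\chi_j>Cb^{29})\le e^{-cb^{25}}$. The translates of this construction by $3C_1b^3ie_2$, $0\le i<b^{10}$, use disjoint sites. So one of them has total cost at most $Cb^{29}$, except with probability $e^{-cb^{35}}=N^{-\xi(1)}$. Its endpoint is joined to $0$ by at most $Cb^{13}$ steps within level $0$.

For $w$ of level $-L$, let $\Pi(w)$ be the quenched probability of going from $w$ to $0$ within $C_2L$ steps without going below level $-L$. It is $\mathcal G_0$-measurable. Since $b^{29}=o(\log N)$, we have shown that $1\lesssim\sum_w\Pi(w)$ if $C_2$ is large.

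If $K\le2C_2L$, the lemma follows from $f_0=1$. Otherwise,
$$\sum_{k<K}f_k\ge\sum_w\Pi(w)\sum_{y:\,y_1<-L}P^y_\omega(T_{-L}\le K/2,\ X_{T_{-L}}=w).$$
The inner sum is independent of $\mathcal G_0$. By translation invariance its mean is $\sum_{l\ge1}\mathbb P(T_l\le K/2)\ge cK$. This proves the first assertion. The second follows from the case $K=N$ and (3.2). ∎

Call a variable bounded by a power of $N$ *forward from $z$* if it differs negligibly from a $\mathcal G_z$-measurable one. By Section 2.3, $p_k(z',x)$ is forward from $z$ whenever $|z'-z|\le1$. Forward variables can be moved in and out of $E[\,\cdot\mid\mathcal G_z]$ at a negligible cost. So if $Y\ge0$ is forward from $z$, the two lemmas give
$$E[f_K(z)Y]\lesssim EY,\qquad KY\lesssim E\Big[\sum_{k<K}f_k(z)\,Y\Bigm|\mathcal G_z\Big].\tag{3.4}$$

## 4. Exposing the environment against the drift

We fix the endpoint at the origin and let the starting point vary:
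$$u_n(y)=p_n(y,0),\qquad\nabla_m(z)=\max_e|u_m(z+e)-u_{m+1}(z)|.$$
Lemma 4.1 bounds the fluctuations of $u$ by $\nabla$. Lemma 4.2 bounds $\nabla$ by the oscillation of $u$ along the walk. Fix $p\ge2$.

The variable $\nabla_m(z)$ is forward from $z$. Call $(m,z)$ *relevant* if $z\leftrightarrow m+1$ and $|z+mv|\le2R^2\sqrt{m+1}$. For all other pairs, $\nabla_m(z)$ is negligible.

**Lemma 4.1.** *Let $U=\sum_ic_iu_{n_i}(y_i)$ have polynomially many terms and deterministic coefficients $|c_i|\le1$. For $0\le m<\max_in_i$, put*
$$\varrho(m,z)=\sum_{i:\,n_i>m}c_i\,p_{n_i-m-1}(y_i,z).$$
*Suppose that $|E[\varrho(m,z)\mid\mathcal G_z]|\lesssim\bar\varrho(m,z)$ for relevant pairs, where $\bar\varrho\ge0$ is deterministic. Then*
$$\|U-EU\|_p^2\lesssim\Big\|\sum_z\Big(\sum_m\bar\varrho(m,z)\nabla_m(z)\Big)^2\Big\|_{p/2}.$$

*Proof.* List the finitely many sites on which $U$ depends in order of nonincreasing level. Let $\mathcal F_z\subset\mathcal G_z$ be generated by the sites up to and including $z$. Let $\omega^z$ be $\omega$ with the vector at $z$ resampled independently. The martingale increments of $U$ are $\Delta_z=E[U(\omega)-U(\omega^z)\mid\mathcal F_z]$.

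The matrix identity $A^n-B^n=\sum_{m<n}A^{n-m-1}(A-B)B^m$ gives
$$U(\omega^z)-U(\omega)=\sum_m\varrho(m,z)(\omega^z)\sum_e\big(\omega^z(z,e)-\omega(z,e)\big)\big(u_m(z+e)-u_{m+1}(z)\big),$$
where $u$ is evaluated at $\omega$. We could subtract $u_{m+1}(z)$ because both vectors at $z$ sum to one.

Condition on $\mathcal G_z$ and the resampled vector. The sum over $e$ is then measurable up to a negligible error, and its modulus is at most $2\nabla_m(z)$. The conditional mean of $\varrho(m,z)(\omega^z)$ is $E[\varrho(m,z)\mid\mathcal G_z]$ evaluated at $\omega^z$, and $\omega^z$ has law $P$. Hence
$$|\Delta_z|\lesssim E\Big[\sum_m\bar\varrho(m,z)\nabla_m(z)\Bigm|\mathcal F_z\Big].$$
Now apply (2.2), Jensen's inequality and (2.3). ∎

Under $P^y_\omega$, the process $u_{n-k}(X_k)$ is a martingale. Given $X_k=z$, its next increment has modulus $\nabla_{n-k-1}(z)$ with probability at least $\eta$. By (2.2), for $q\ge2$ and $K\le n$,
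$$\sum_{k<K}\sum_zp_k(y,z)\nabla_{n-k-1}(z)^q\le C_q\,E^y_\omega|u_{n-K}(X_K)-u_n(y)|^q.\tag{4.1}$$

For $n\ge2K$ and $y\in\mathbb R^d$, define the cylinders
$$Z_K(n,y)=\{(m,z):n-K\le m<n,\ |z-y-(n-m)v|\le R^3\sqrt K\},$$
$$Z'_K(n,y)=\{(m,z):|m-n|<K,\ |z-y-(n-m)v|\le2R^3\sqrt K\}.$$
Each has $K^{1+d/2}N^{o(1)}$ points. Define also the energy and the oscillation
$$I_K(n,y)=K^{-d/2}\sum_{(m,z)\in Z_K(n,y)}\nabla_m(z)^2,\qquad J_K(n,y)=E\,E^y_\omega|u_{n-K}(X_K)-u_n(y)|^p.$$

**Lemma 4.2.** *We have*
$$E\,I_K(n,y)^{p/2}\lesssim K^{-1-d/2}\sum_{(n',y')\in Z'_K(n,y)}J_K(n',y').$$

*Proof.* The $\sigma$-algebras $\mathcal G_z$ are nested. So (3.4) and (2.3) give
$$\|I_K(n,y)\|_{p/2}\lesssim K^{-1-d/2}\Big\|\sum_{(m,z)\in Z_K(n,y)}\ \sum_{k<K}\sum_{y'}p_k(y',z)\nabla_m(z)^2\Big\|_{p/2}.$$
Put $n'=m+k+1$. By (2.4), the terms with $(n',y')\notin Z'_K(n,y)$ are negligible. By (4.1) with $q=2$, the remaining sum is at most
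$$C\sum_{(n',y')\in Z'_K(n,y)}E^{y'}_\omega|u_{n'-K}(X_K)-u_{n'}(y')|^2.$$
Jensen's inequality finishes the proof. ∎

## 5. Proof of Theorem 1.3

The two lemmas of Section 4 bound the error in the local limit theorem in terms of itself. We show that the bound gains a small power of $N$, so that it can be absorbed.

Put $n^*=\lfloor v_1n/2\rfloor$ and
$$F_n(y)=u_n(y)-\bar p_n(-y)f_{n^*}.$$
Then $EF_n(y)=0$. For $n\asymp N$, the variable $F_n(y)$ is forward from $y$. Indeed, if $y_1\le-n^*$ then $f_{n^*}$ is $\mathcal G_y$-measurable, and otherwise $\bar p_n(-y)$ is negligible.

For a field $\phi$, set
$$[\phi]_N^p=N^{dp/2-1-d/2}\sum_{N\le n<2N}\sum_yE|\phi_n(y)|^p.$$
The normalization makes a Gaussian kernel of order one. Define
$$\alpha=\max\Big\{0,\limsup_N\frac{\log[u]_N}{\log N}\Big\},\qquad\beta=\max\Big\{\alpha-\gamma,\limsup_N\frac{\log[F]_N}{\log N}\Big\}.$$
Both are finite. We shall prove that $\alpha=0$ and $\beta=-\gamma$.

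**Step 1: the total energy.** We claim that
$$\Big\|\sum_z\Big(\sum_{m\le CN}\sqrt{\tfrac{m+1}N}\,\nabla_m(z)\Big)^2\Big\|_{p/2}\lesssim N^{2\alpha-2\gamma}.\tag{5.1}$$
Let $K\le CN$ be a power of $2$. The relevant pairs with $2K\le m<4K$ lie in the two cylinders $Z_K(n,-nv)$, $n\in\{3K,4K\}$. By Jensen's inequality and (3.4),
$$\sum_{y'}J_K(n',y')\le C\sum_zE[f_K(z)u_{n'-K}(z)^p]\lesssim\sum_zEu_{n'-K}(z)^p.$$
In Lemma 4.2 we have $K<n'-K<4K$. The definition of $\alpha$ therefore gives
$$\Big\|\sum_{2K\le m<4K}\sum_z\nabla_m(z)^2\Big\|_{p/2}\lesssim K^{-d/2}N^{2\alpha}.$$

Since $v\ne0$, each $z$ is relevant for at most $CR^2\sqrt K$ of these $m$. By Cauchy–Schwarz, this range of $m$ contributes $\lesssim N^{2\alpha-1}K^{(3-d)/2}\le CN^{2\alpha-2\gamma}$ to (5.1). There are $O(\log N)$ ranges, and $m=0$ contributes $O(1/N)$. This proves (5.1).

**Step 2: the prefactor.** Let $n,n'\asymp N$, and apply Lemma 4.1 to $U=f_n-f_{n'}$. By (3.2), $|E[\varrho(m,z)\mid\mathcal G_z]|$ is $\lesssim N^{-1/2}$ for $m\le\min(n,n')/2$, and is $\lesssim1$ for all $m$. So we may take $\bar\varrho=\sqrt{(m+1)/N}$. By (5.1), and then by telescoping over dyadic scales,
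$$\|f_n-f_{n'}\|_p\lesssim N^{\alpha-\gamma},\qquad\|f_n\|_p\lesssim N^{(\alpha-\gamma)^+}.\tag{5.2}$$

**Step 3: the error in terms of local energies.** Let $N\le n<2N$ and $y\leftrightarrow n$. For $U=F_n(y)$ we have
$$\varrho(m,z)=p_{n-m-1}(y,z)-\bar p_n(-y)f_{n^*-m-1}(z),$$
where the last term is absent if $m\ge n^*$.

Suppose first that $(m,z)$ is relevant and $m\le n^*/2$. Lemma 3.1 and (2.5) give
$$|E[\varrho(m,z)\mid\mathcal G_z]|\lesssim|\bar p_{n-m-1}(z-y)-\bar p_n(-y)|+N^{-(d+1)/2}\lesssim N^{-d/2}\sqrt{\tfrac{m+1}N}.$$
For $m>n^*/2$ we bound the two terms separately. With $k=n-m-1$, this gives
$$|E[\varrho(m,z)\mid\mathcal G_z]|\lesssim N^{-d/2}+(1+k)^{-d/2}\mathbf 1\{|z-y-kv|\le R^2\sqrt k\}.$$
Hence we may take
$$\bar\varrho(m,z)=N^{-d/2}\sqrt{\tfrac{m+1}N}+\sum_KK^{-d/2}\mathbf 1\{(m,z)\in Z_K(n,y)\},$$
where $K$ runs over the powers of $2$ in $[1,N/4]$.

Each $z$ occurs in $Z_K(n,y)$ for at most $CR^3\sqrt K$ values of $m$. Lemma 4.1, (5.1) and Cauchy–Schwarz yield
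$$\|F_n(y)\|_p\lesssim N^{-d/2+\alpha-\gamma}+\sum_KK^{-(d-1)/4}\|I_K(n,y)^{1/2}\|_p.$$
By (2.4), $F_n(y)$ is negligible for all but $N^{d/2+o(1)}$ sites $y$. Therefore
$$[F]_N\lesssim N^{\alpha-\gamma}+\max_KK^{-(d-1)/4}\,[I_K^{1/2}]_N.\tag{5.3}$$

**Step 4: two bounds on the local energy.** For $1\le K\le N/4$, put
$$W_K^p=N^{dp/2-1-d/2}\sum_{3N/4\le n\le3N}\sum_yJ_K(n,y).$$
We claim that for all $1\le K,T\le N/4$,
$$[I_K^{1/2}]_N\lesssim W_K,\qquad[I_K^{1/2}]_N\lesssim\sqrt K\,T^{-1/p}\,W_T.\tag{5.4}$$
A given point lies in $\lesssim K^{1+d/2}$ of the cylinders $Z'_K(n,y)$ with $y\in\mathbb Z^d$. So the first bound follows by summing Lemma 4.2.

For the second, Hölder's inequality and the same count give
$$\sum_{N\le n<2N}\sum_yEI_K(n,y)^{p/2}\lesssim K^{p/2}\sum_{3N/4\le m<2N}\sum_zE\nabla_m(z)^p.$$
With $m$ in the same range, (3.4) and (4.1) with $q=p$ give
$$T\sum_{m,z}E\nabla_m(z)^p\lesssim\sum_{m,z}\sum_{k<T}\sum_yE[p_k(y,z)\nabla_m(z)^p]\le C\sum_{3N/4\le n\le3N}\sum_yJ_T(n,y).$$
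This proves (5.4).

**Step 5: the oscillation in terms of the error.** Write
$$\begin{aligned}u_{n-K}(X_K)-u_n(y)={}&F_{n-K}(X_K)-F_n(y)\\&+\big(\bar p_{n-K}(-X_K)-\bar p_n(-y)\big)f_{(n-K)^*}\\&+\bar p_n(-y)\big(f_{(n-K)^*}-f_{n^*}\big).\end{aligned}$$
Since $F_{n-K}(z)$ is forward from $z$, (3.4) gives
$$\sum_yE\,E^y_\omega|F_{n-K}(X_K)|^p=\sum_zE[f_K(z)|F_{n-K}(z)|^p]\lesssim\sum_zE|F_{n-K}(z)|^p.$$
So the first line contributes $\lesssim N^\beta$ to $W_K$.

In the other two lines, only $N^{d/2+o(1)}$ sites $y$ matter, and we may assume that $|X_K-y-Kv|\le R^2\sqrt K$. By (3.3) and (2.5), the difference of annealed kernels is then $\lesssim N^{-d/2}\sqrt{K/N}$. Using (5.2) and $\beta\ge\alpha-\gamma$, we obtain
$$W_K\lesssim N^\beta+N^{\alpha-1/2}\sqrt K.\tag{5.5}$$

**Step 6: absorption.** Fix $\delta\in(0,1)$ and let $T=\lceil N^\delta\rceil$. For $K\le T^{1/p}$, use the second bound of (5.4) together with (5.5). The corresponding term of (5.3) is
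$$\lesssim T^{-1/(2p)}W_T\lesssim N^{\beta-\delta/(2p)}+N^{\alpha-\gamma+\delta}.$$
For $K>T^{1/p}$, use the first bound. The term is then
$$\lesssim K^{-1/4}N^\beta+K^{(3-d)/4}N^{\alpha-1/2}\lesssim N^{\beta-\delta/(4p)}+N^{\alpha-\gamma}.$$
Thus $\beta\le\max\{\beta-\delta/(4p),\ \alpha-\gamma+\delta\}$ for every $\delta\in(0,1)$. This forces $\beta=\alpha-\gamma$.

Now $u_n(y)=F_n(y)+\bar p_n(-y)f_{n^*}$, so (3.3) and (5.2) give $[u]_N\lesssim N^{(\alpha-\gamma)^+}$. Hence $\alpha\le(\alpha-\gamma)^+$. It follows that $\alpha=0$ and $\beta=-\gamma$, for every $p\ge2$.

**Step 7: conclusion.** By (5.2), $f_n$ converges in every $L^p$ to a limit $f\ge0$ of mean one, and
$$\|f_n-f\|_p\le n^{-\gamma+o(1)}.\tag{5.6}$$
The identity $f_{n+1}(0)=\sum_ef_n(-e)\omega(-e,e)$ passes to the limit, and it says that $f\,dP$ is invariant. By Theorem 1.2, $f=dQ/dP$.

Keeping a single term of $[F]_n$ gives $\|F_n(y)\|_p\le n^{-d/2-\gamma+(1+d/2)/p+o(1)}$. Since $p$ is arbitrary and the norms increase with $p$, the term $(1+d/2)/p$ can be dropped. We have $p_n(0,x)(\omega)=u_n(-x)(\sigma_x\omega)$, so (5.6) and (3.3) give (1.2).

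For the supremum bound, apply Markov's inequality with large $p$ and a union bound over $|x|\le n$. The sum in (1.1) is then bounded using (2.4) and $Ef=1$. The almost sure statements follow from the Borel–Cantelli lemma. ∎

## 6. Proof of Theorem 1.4

The upper bound follows from (1.2) and (2.4). We prove the lower bounds.

### 6.1. Dimensions three and higher

Take $N=n$. For a probability vector $\mathbf a$ on $\mathcal E_d$, put
$$\Lambda_y(\mathbf a)=\sum_e\mathbf a(e)\bar p_n(-y-e)-\bar p_{n+1}(-y).$$
We have $\varepsilon_n=\sum_yE|u_n(y)-\bar p_n(-y)f|$ and $u_{n+1}(y)=\sum_e\omega(y,e)u_n(y+e)$. Hence
$$\sum_yE\big[f\,|\Lambda_y(\omega(y,\cdot))|\big]\le\varepsilon_{n+1}+2d\,\varepsilon_n.$$

Only sites with $|y+nv|\le2R^2\sqrt n$ matter. For these, $|\Lambda_y|\lesssim n^{-(d+1)/2}$, and $\omega(y,\cdot)$ is independent of $f_{n^*}$. Replacing $f$ by $f_{n^*}$ and using (5.6) gives
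$$\sum_yE|\Lambda_y(\omega(0,\cdot))|\le\varepsilon_{n+1}+2d\,\varepsilon_n+n^{-1/2-\gamma+o(1)}.\tag{6.1}$$

On the other hand,
$$\sum_y(-y-nv)\Lambda_y(\mathbf a)=\sum_e\mathbf a(e)e-\mathbb E[X_{n+1}-X_n].$$
The local drift has positive $L^1$ distance from the set of constant vectors. So the left side of (6.1) is at least $n^{-1/2-o(1)}$, and the same follows for $\varepsilon_n+\varepsilon_{n+1}$. ∎

### 6.2. Dimension two

The local drift has a fixed positive first coordinate, so $(\mathscr P)$ holds. By symmetry, $v_2=0$. Fix $\delta\in(0,1)$, let $K=\lfloor N^{1-\delta}\rfloor$, and set
$$B=\{z:|z-kv|\le R^2\sqrt K\text{ for some }k\le K\},\qquad S=\sum_{z\in B}s_z.$$
Then $\#B\lesssim K^{3/2}$ and $|S|\lesssim K^{3/4}$. For $N\le n<2N$, put
$$U_n=\sum_xx_2\,p_n(0,x),\qquad U'_n=\sum_xx_2\,\bar p_n(x)f(\sigma_x\omega).$$
By (2.4) and $f\in L^2$,
$$|E[S(U_n-U_n')]|\lesssim K^{3/4}N^{1/2}\varepsilon_n.\tag{6.2}$$
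We show that $S$ is correlated much more strongly with $U_n$ than with $U_n'$.

Let $\omega'$ be $\omega$ with $s_z$ flipped, and put
$$Y_m(z)=E^{z+e_2}_{\omega'}\langle X_m,e_2\rangle-E^{z-e_2}_{\omega'}\langle X_m,e_2\rangle.$$
This variable is forward from $z$ and has mean $2$. It is also nonnegative. To see this, couple the two walks so that they make the same horizontal steps at the same times and stay together once they meet. Their vertical distance is even and changes by at most $2$ in a step, so they never cross.

The matrix identity used in Lemma 4.1 gives
$$E[s_zU_n]=\tfrac12E\big[s_z(U_n(\omega)-U_n(\omega'))\big]=\lambda\sum_{k<n}E[p_k(0,z)Y_{n-k-1}(z)].$$
All terms are nonnegative. By (3.1) and Lemma 3.2, the $k$th expectation is at least $N^{-o(1)}\bar p_k(z)-N^{o(1)}k^{-3/2}$. Summing over $K/2\le k\le K$ and $|z-kv|\le R^2\sqrt K$ gives
$$E[SU_n]\ge KN^{-o(1)}.\tag{6.3}$$

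Next let $c(z)=E[s_zf]$. By Bessel's inequality and (5.6),
$$\sum_{|z|>N^*}c(z)^2\le\|f-f_{N^*}\|_2^2\lesssim N^{-1/2}.$$
The probability measure $\mu=\frac1N\sum_{N\le n<2N}\bar p_n$ satisfies $\mu(x)\lesssim N^{-3/2}$, so its $\ell^2$ norm is $\lesssim N^{-3/4}$. For $z\in B$, (2.4) and Cauchy–Schwarz give
$$\frac1N\sum_n|E[s_zU'_n]|\lesssim\sqrt N\sum_{x:\,|x-z|>N^*}\mu(x)|c(z-x)|\lesssim N^{-1/2}.$$
So the average of $|E[SU_n']|$ over $n$ is $\lesssim KN^{-\delta/2}$. Together with (6.2) and (6.3), this gives
$$\frac1N\sum_n\varepsilon_n\ge K^{1/4}N^{-1/2-o(1)}.$$
Since $\delta$ is arbitrary, the proof is complete. ∎

## 7. Two walks in the same environment

We now assume only the hypotheses of Theorem 1.5. Let $\psi(t)$ be $1+t$ for $d=2$, $\log(e+t)$ for $d=3$, and $1$ for $d\ge4$. Then $\hat{\mathbb E}[V\psi(V)]<\infty$ in every dimension. For $d\ge4$ this holds because $V\le\tau_1$.

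Put $g_0=1$, and let $g_m$ be the total quenched weight of the bridges of height $m$ that end at $0$. By translation invariance, $Eg_m=r_m$. The goal of this section is the following bound.

**Proposition 7.1.** $\sum_{m=1}^nEg_m^2\le Cn$.

The proof multiplies two estimates. The probability that two walks meet below level $n$, summed over their initial separation, is $O(n/G)$. The number of their later meetings is $O(G)$. Here $G$ is a Green function, and it cancels.

Let $H_0$ be the set of sites of level $0$. For $y\in H_0$, let $\mathsf P^y$ be the law of two independent $\hat{\mathbb P}$-walks, the second translated by $y$. Their common cuts $0=\lambda_0<\lambda_1<\cdots$ form a renewal process with renewal probabilities $r_l^2\ge\kappa^2$. They divide the pair into *blocks*, which are i.i.d. once each path is translated to start at $0$.

Let $Y_j\in H_0$ be the difference of the points at which the two walks enter level $\lambda_j$. It is a symmetric random walk whose step law charges all of $H_0$. A block *intersects* if its two paths, without their final sites, share a site. Let $\iota\ge1$ be the index of the first intersecting block.

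**Lemma 7.2.** *The function $\mathsf m(y)=\mathsf E^y[\psi(|Y_1|);\,\iota=1]$ is summable.*

*Proof.* First consider two independent sequences of cuts started from levels $0$ and $j$. Let $j+\Lambda$ be their first common level. For $0<s<1$, we have $\sum_ir_{i+j}r_is^i=\mathsf E[s^\Lambda]\sum_ir_i^2s^i$. By (2.1),
$$\kappa^2\,\frac{1-\mathsf Es^\Lambda}{1-s}\le\sum_ir_i(r_i-r_{i+j})s^i\le j.$$
Hence $\mathsf E\Lambda\le j/\kappa^2$.

Next let $n_l$ be the number of sites of level $l$ visited by a $\hat{\mathbb P}$-walk. Let $V_l$ be the size of the slab containing these sites. Decomposing by the starting level of that slab and using $r_i\le1$, we get
$$\hat{\mathbb E}n_l\le\hat{\mathbb E}V,\qquad\hat{\mathbb E}[n_l\psi(V_l)]\le\hat{\mathbb E}[V\psi(V)].\tag{7.1}$$

Under $\mathsf P^0$, let $w,w'$ be the entry points of the two walks at their first common cut above $l$. Put
$$\Xi_l=\sum_{x,x'}\psi(|w-x|+|w'-x'|),$$
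where $x$ and $x'$ run over the sites of level $l$ visited by the first and second walk respectively. Translating the second walk by $y$ makes the first block intersect only if $y=x-x'$ for such a pair with $l<\lambda_1$. In that case $|Y_1|\le|w-x|+|w'-x'|$. Therefore
$$\sum_y\mathsf m(y)\le\sum_l\mathsf E^0[\Xi_l;\,l<\lambda_1].$$
Decomposing by the last common cut not exceeding $l$ gives $\mathsf E^0\Xi_l\ge\kappa^2\sum_{j\le l}\mathsf E^0[\Xi_j;\,j<\lambda_1]$. So it suffices to bound $\mathsf E^0\Xi_l$ uniformly in $l$.

Condition on each walk up to the end of its slab containing level $l$. The two end levels differ by some $j\le V_l+V_l'$. Each walk then needs at most $j+\Lambda$ more slabs to reach a common cut. Given the other walk, this number of slabs is a stopping time.

By Wald's identity, the conditional mean of $|w-x|+|w'-x'|$ is therefore at most $C(V_l+V'_l)$. Since $\psi$ is concave,
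$$\mathsf E^0\Xi_l\le C\,\mathsf E^0\big[n_ln_l'(\psi(V_l)+\psi(V_l'))\big].$$
This is bounded, by independence and (7.1). ∎

Let $n$ be large and $s=1-1/n$. Put
$$G_s(y)=\sum_js^j\mathsf P^y(Y_j=0),\qquad G=G_s(0),\qquad a_s(y)=G-G_s(y).$$
The characteristic function $\varphi$ of a step is real and satisfies $1-\varphi(\theta)\ge c|\theta|^2$ on $[-\pi,\pi]^{d-1}$. With $d\theta$ the normalized Lebesgue measure,
$$G=\int\frac{d\theta}{1-s\varphi}\le C\psi(n),\qquad0\le a_s(y)=\int\frac{1-\cos\langle\theta,y\rangle}{1-s\varphi}\,d\theta\le C\psi(|y|).\tag{7.2}$$

Let $\mathcal I(y)$ be the annealed probability that the sets $\{X_t:t\le T_n,\ t<D\}$ of two walks meet, when the walks run in the *same* environment from $0$ and $y$.

**Lemma 7.3.** $\sum_{y\in H_0}\mathcal I(y)\le Cn/G$.

*Proof.* The weights of two paths with disjoint departure sites are independent. So the probability of not meeting is unchanged if the walks use independent environments, and we assume that they do.

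The event that both walks have $D=\infty$ contributes at most $\mathsf P^y(\iota\le n+1)\le C\mathsf E^ys^\iota$. By the Markov property,
$$G_s(y)\ge\mathsf E^y[s^\iota G_s(Y_\iota)]=G\,\mathsf E^ys^\iota-\mathsf E^y[s^\iota a_s(Y_\iota)].$$
Sum over $y$. We have $\sum_yG_s(y)=n$, and counting measure is invariant for $Y$. So (7.2) and Lemma 7.2 give
$$G\sum_y\mathsf E^ys^\iota\le n+C\sum_{j\ge1}s^j\sum_y\mathsf m(y)\le Cn.$$

It remains to treat walks with $D<\infty$. Let $\Theta_j$ be the expected number of sites of level $j$ visited before $D$, on the event $D<\infty$. We claim that
$$\Theta_j\le\hat{\mathbb E}[V;\,V>j].\tag{7.3}$$
For $i\ge0$, consider the path from time $T_i$ until it next visits level $i-1$. Let $\nu_i$ count its sites of level $i+j$ if this piece is finite, and put $\nu_i=0$ otherwise. The environment at levels $\ge i$ is fresh at time $T_i$. So the $\nu_i$ are identically distributed, with mean $\Theta_j$.

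Let $l_1$ be the first cut. If $i\ge l_1$, a finite piece lies within one slab. The sum of $\nu_i$ over the levels of a slab of size $V$ is at most $V\mathbf 1\{V>j\}$. Hence
$$\frac1k\sum_{i<k}\mathbb E[\nu_i;\,i\ge l_1]\le\hat{\mathbb E}[V;\,V>j].$$
Truncating $\nu_i$ and letting $k\to\infty$ proves (7.3).

Now take a union bound over the meeting site and sum over $y$. By (7.1) and (7.3), the pairs in which some walk has $D<\infty$ contribute at most
$$2\sum_{j\le n}\Theta_j(\Theta_j+\hat{\mathbb E}V)\le C\,\hat{\mathbb E}[V\min(V,n)]\le\frac{Cn}{\psi(n)}\,\hat{\mathbb E}[V\psi(V)].$$
The last step uses that $\psi(t)$ and $t/\psi(t)$ are nondecreasing. By (7.2), this is at most $Cn/G$. ∎

Let $q(y,y')$ be the sum of $E[\omega(\pi)\omega(\pi')]$ over the pairs of bridges from $0$ and $y$ that have equal height, no common intermediate cut, and endpoints differing by $y'$.

Put $h(y)=P^y_\omega(D=\infty)$ and $\Gamma(y)=E[h(0)h(y)]$. By ellipticity, $\Gamma>0$ on $H_0$. Since $P$ is mixing, $\Gamma(y)\to\kappa^2$ as $|y|\to\infty$. So $c\le\Gamma\le1$.

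**Lemma 7.4.** $\sum_{j\le n}q^j(0,0)\le CG$.

*Proof.* Decomposing two walks with $D=\infty$ at their first common cut gives $q\Gamma\le\Gamma$. So $\tilde q(y,y')=q(y,y')\Gamma(y')/\Gamma(y)$ is substochastic, and $\tilde q^j(0,0)=q^j(0,0)$. The weights of non-intersecting pairs factorize, so
$$q(y,y')\ge\mathsf P^y(Y_1=y',\ \iota>1).$$

Fix $y_0\in H_0\setminus\{0\}$. By ellipticity, $q(0,y_0)>0$. Let $\zeta$ be the hitting time of $0$ by $Y$. Let $\mathbf t$ be an independent time with $\mathsf P(\mathbf t\ge i)=s^i$. Decomposing the $\tilde q$-chain at its last visit to $0$ up to time $\mathbf t$ gives
$$1\ge c(y_0)\,\mathsf P^{y_0}(\iota>\mathbf t,\ \zeta>\mathbf t)\sum_js^jq^j(0,0).\tag{7.4}$$

We have $\mathsf P^y(\zeta>\mathbf t)=a_s(y)/G$. Let $G^0_s(y_0,y)=\sum_js^j\mathsf P^{y_0}(Y_j=y,\,\zeta>j)$. A union bound over the intersecting block, the Markov property and (7.2) give
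$$\mathsf P^{y_0}(\iota>\mathbf t,\ \zeta>\mathbf t)\ge\frac1G\Big(a_s(y_0)-C\sum_yG^0_1(y_0,y)\,\mathsf m(y)\Big).\tag{7.5}$$

The function $G^0_s(y_0,y)=G_s(y-y_0)-G_s(y_0)G_s(y)/G$ is symmetric. It is at most $G_s^0(y,y)\le2a_s(y)$. As $s\uparrow1$, $a_s$ converges to the function $a_1$ given by the integral in (7.2). Therefore
$$G^0_1(y_0,y)\le2\min\{a_1(y_0),a_1(y)\}.$$

By the Riemann–Lebesgue lemma, $a_1(y_0)\to\int(1-\varphi)^{-1}d\theta\in(0,\infty]$ as $|y_0|\to\infty$. If this integral is finite, the same lemma gives $G_1^0(y_0,y)\le G_1(y-y_0)\to0$. In both cases, $G^0_1(y_0,y)/a_1(y_0)$ is at most $2$ and tends to $0$ for each fixed $y$.

By Lemma 7.2 and dominated convergence, we can fix $y_0$ so that the bracket in (7.5) is at least $a_1(y_0)/2$ for all large $n$. The lemma follows from (7.4), since $s^j\ge c$ for $j\le n$. ∎

*Proof of Proposition 7.1.* By translation invariance, $Eg_m^2$ is the sum of $E[\omega(\pi)\omega(\pi')]$ over $y\in H_0$ and over pairs of bridges of height $m$ from $0$ and $y$ with the same endpoint.

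Split such a pair at the first common cut that both bridges enter at the same site. Let $\Upsilon(y)$ be the total annealed weight of the possible first parts of height at most $n$, with $\Upsilon(0)=1$. Different blocks use different levels, so
$$\sum_{m=1}^nEg_m^2\le\sum_y\Upsilon(y)\sum_{j\le n}q^j(0,0).$$

Continue a first part by two walks that never go below its final level. This multiplies its weight by $\Gamma(0)$. Distinct first parts give disjoint events, and on each of them the walks meet. Hence $\Upsilon(y)\Gamma(0)\le\mathcal I(y)$. Lemmas 7.3 and 7.4 finish the proof. ∎

## 8. Proof of Theorem 1.5

We first build a measure that is invariant from one regeneration time to the next, and then spread it over the times in between.

By Proposition 7.1, a subsequence of $\frac1n\sum_{m=1}^ng_m$ converges weakly in $L^2(P)$. The limit $g\ge0$ has mean $\kappa$ and depends only on the negative levels.

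Splitting a bridge at its last intermediate cut gives
$$g_m(\omega)=\sum_\pi\omega(\pi)\,g_{m-\mathrm{height}(\pi)}(\sigma_{\pi_0}\omega).$$
Here $\pi$ runs over the irreducible bridges of height at most $m$ that end at $0$, and $\pi_0$ is the starting point of $\pi$. Keep finitely many $\pi$, pass to the limit, and then restore the others. This gives the inequality $\ge$ in
$$g(\omega)=\sum_\pi\omega(\pi)\,g(\sigma_{\pi_0}\omega).\tag{8.1}$$
The two factors in each term are independent, and $\sum_\pi E\omega(\pi)=1$. So both sides have mean $\kappa$, and (8.1) holds a.s.

Define
$$\vartheta(\omega,X)=(\sigma_{X_1}\omega,\ X_{1+\cdot}-X_1),\qquad d\mu=g(\omega)\mathbf 1\{D=\infty\}\,d\mathbf P^0.$$
Decompose according to the first slab and use the translation invariance of $P$. Then (8.1) shows that $\vartheta^{\tau_1}$ preserves $\mu$. Since $g$ is independent of the nonnegative levels, the path marginal of $\mu$ is $\kappa^2\hat{\mathbb P}$. Therefore
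$$\int\Psi\,d\bar\mu=\frac1{\kappa^2\bar\tau}\int\sum_{t<\tau_1}\Psi\circ\vartheta^t\,d\mu$$
defines a $\vartheta$-invariant probability measure. The image of $\mathbf P^0$ under $\vartheta$ is at most $2d\,\mathbf P^0$, so $\bar\mu\ll\mathbf P^0$. Let $Q\ll P$ be the environment marginal of $\bar\mu$.

For bounded measurable $\varphi$, the law of large numbers for martingales gives
$$\frac1n\sum_{k<n}\big(\varphi(\sigma_{X_{k+1}}\omega)-\mathfrak R\varphi(\sigma_{X_k}\omega)\big)\to0$$
$\mathbf P^0$-a.s., and hence $\bar\mu$-a.s. Under $\bar\mu$, every term has mean $\int(\varphi-\mathfrak R\varphi)\,dQ$. By bounded convergence this integral vanishes, so $Q$ is invariant. Theorem 1.2 gives equivalence and uniqueness.

Conversely, suppose that such a $Q$ exists and that $\langle X_n,\ell\rangle\to\infty$ a.s. By ergodicity, $X_n/n$ converges a.s. to a deterministic $v$. Kesten [12] proved that partial sums of a stationary sequence that tend to $+\infty$ grow at least linearly. The increments of $X$ are stationary when the environment has law $Q$, so $\langle v,\ell\rangle>0$. ∎

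## Appendix

### A.1. Proof of Lemma 2.3

We may assume that $t\ge R^{10}$ and $w\leftrightarrow t$. The increments of $(\tau_j,X_{\tau_j})$ lie in the lattice $\mathbb L=\{(t,w):w\leftrightarrow t\}$, which has index $2$ in $\mathbb Z^{1+d}$.

Their support contains $(1,e_1)$ and $(2,e_1\pm e_i)$ for $i\ge2$. It also contains $(4,2e_1)$, through the steps $e_1,-e_1,e_1,e_1$. The differences of these points generate $\mathbb L$.

Let $S_j$ be the sum of $j$ such increments. Let $\mathfrak n$ be the centred Gaussian density with the covariance of $(\tau_1,X_{\tau_1}-v\tau_1)$ under $\hat{\mathbb P}$. Third moments are finite, so the lattice local limit theorem [5, Theorem 22.1] gives, uniformly on $\mathbb L$,
$$\mathbb P\big(S_j=(t,w)\big)=2j^{-(d+1)/2}\,\mathfrak n\Big(\frac{(t-j\bar\tau,\ w-tv)}{\sqrt j}\Big)+O(j^{-(d+2)/2}).$$

Put $j_0=t/\bar\tau$. As for (2.4), only $|j-j_0|\le R^2\sqrt t$ matters. In this range, replace $j^{-(d+1)/2}$ and $\sqrt j$ by their values at $j_0$. Each term changes by $O(R^2t^{-(d+2)/2})$.

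What remains is a Riemann sum in the first coordinate of $\mathfrak n$, equal to $\bar\tau^{-1}\mathfrak g_t(w)+O(t^{-(d+1)/2})$. The total error is $O(R^4t^{-(d+1)/2})$. Finally, convolve with the law of $(\tau_1,X_{\tau_1})$. We may restrict to $\tau_1\le R$, and (2.5) then bounds the additional error by $CRt^{-(d+1)/2}$. ∎

### A.2. Proof of Corollary 1.6

Let $P$ be uniformly elliptic and i.i.d., and let the walk be directionally transient. After a relabelling of the axes, [14] proves the following two estimates. They are its display (5) and the first step in the proof of its proposition "From crossing probabilities to speed".

(a) For some $\beta_0\in(0,1)$, $P\big(P^0_\omega(T_N<T_{-1})<N^{-\beta_0}\big)=N^{-\xi(1)}$.

(b) With annealed probability at least $1-Ce^{-cN}$, the walk stays within distance $CN^2$ of the origin until it leaves the levels $[0,N]$.

The substance of the corollary lies in (a). We only observe that these estimates imply $(\mathscr P)$.

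Consider the box $\{-N/2<y_1<N,\ |y_j|<25N^3\text{ for }j\ge2\}$. Consider also the starting points $x$ with $N/3\le x_1<N$ and $|x_j|<N^3$ for $j\ge2$. By [3], $(\mathscr P)$ holds if, uniformly in these $x$, the annealed probability of leaving the box other than through level $N$ is $N^{-\xi(1)}$.

Divide the walk into successive attempts. An attempt ends when the walk has lost one level, or gained $2N$ levels, since the attempt began. In the second case it succeeds.

By (a), (b), Markov's inequality and a union bound, the following holds outside a set of environments of probability $N^{-\xi(1)}$. From every site of the box, an attempt succeeds with quenched probability at least $(2N)^{-\beta_0}$, and it travels further than $CN^2$ with quenched probability $N^{-\xi(1)}$.

In such an environment, except with probability $N^{-\xi(1)}$, one of the first $N^{(1+\beta_0)/2}$ attempts succeeds and no attempt up to that one travels further than $CN^2$. During these attempts the walk loses $o(N)$ levels and moves $o(N^3)$ sideways. It therefore leaves the box through level $N$. ∎
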